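\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{xmainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The Denjoy-Wolff alternative and\\ periodic automorphisms without fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a bounded, contractible, complete hyperbolic domain in $\C^3$ which omits the origin and is invariant under the map
$$(z_1,z_2,z_3)\mapsto(-z_1,\,e^{2\pi i/3}z_2,\,e^{2\pi i/5}z_3).$$
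It follows that the Denjoy-Wolff alternative, by which a holomorphic self-map has either a fixed point or compactly divergent iterates, holds on all contractible taut manifolds of dimension $n$ if and only if $n\leq2$.

We also show that $\C^n$, for $n\geq4$, admits a fixed-point free holomorphic automorphism of every order which is not a prime power. This answers the holomorphic fixed point problem for affine space in the negative.
\end{abstract}

{\footnotesize {\it Keywords:} Denjoy-Wolff theorem. Iteration. Taut manifold. Periodic automorphism. Fixed point problem. Lagrangian cone. Runge domain.}

\section{Introduction}

The Denjoy-Wolff theorem makes two assertions about a fixed-point free holomorphic self-map $f$ of the unit disc $\mathbb{D}$: the orbits leave every compact set, and they all tend to one boundary point. In several variables, the second assertion depends on the shape of the boundary. Herv\'e \cite{herve} found its correct form for the bidisc, and Chu \cite{chu} has recently extended that form to bounded symmetric domains of finite rank, under a condition on the limit points of one orbit. Results of this kind all start from the first assertion (cf.\,\cite[Lemma 5.3]{chu}), which is always true on a bounded convex domain in $\C^n$. Our subject is how far this first assertion extends.

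Let us say that a complex manifold $M$ satisfies the {\it Denjoy-Wolff alternative} if each holomorphic map $f:M\longrightarrow M$ either has a fixed point or has {\it compactly divergent} iterates, that is, $f^k(K)\cap K=\emptyset$ for every compact $K\subset M$ and all large $k$. This is also known as the weak Wolff-Denjoy theorem. Its natural setting is the class of taut manifolds, which includes those that are complete for the Kobayashi distance. The rotations of an annulus show that a topological hypothesis is needed.

Abate \cite{ab} conjectured that the alternative holds on every acyclic taut manifold, and proved it in dimension at most two. Huang \cite{hu} proved it for contractible strongly pseudoconvex domains. Abate and Heinzner \cite{ah} disproved the conjecture in high dimensions, by means of periodic automorphisms. Dimension three has remained open. The most recent work there, by Chandel, Chatterjee and Sur \cite{ccs}, establishes the alternative for a class of non-convex domains in $\C^3$.

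Whether a periodic automorphism must have a fixed point is also a basic question for $\C^n$ itself. It is the holomorphic form of the fixed point problem for affine space (see \cite{kr} for the algebraic form). The answer is affirmative if the order is a prime power, by Smith theory \cite{br}, and if the automorphism is polynomial \cite{pr}. Derksen and Kutzschebauch \cite{dk} constructed holomorphic actions on $\C^n$ which cannot be linearised, but these have fixed points. We know of no earlier example of a finite group acting holomorphically on some $\C^n$ without a fixed point.

The following result is proved in Theorem \ref{three} and Theorem \ref{four}.

\begin{xmainthm}
{\rm (i)} Let $p_1,p_2,p_3>1$ be pairwise coprime integers. There is a bounded, contractible, complete hyperbolic domain $D\subset\C^3\setminus\{0\}$ which is invariant under
$$f(z_1,z_2,z_3)=(e^{2\pi i/p_1}z_1,\,e^{2\pi i/p_2}z_2,\,e^{2\pi i/p_3}z_3).$$
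Consequently, the Denjoy-Wolff alternative holds on all contractible taut manifolds of dimension $n$ if and only if $n\leq2$.

{\rm (ii)} Let $n\geq4$ and $m\geq 2$. Then $\C^n$ admits a fixed-point free holomorphic automorphism of order $m$ if and only if $m$ is not a prime power.
\end{xmainthm}

Three primes are essential in (i). An obstruction going back to Smith \cite{sm} forces a fixed point in complex dimension three when the order has only two prime factors. For such orders, the dimension in (ii) is therefore optimal. The Appendix contains short proofs of this obstruction and of Abate's result. We do not know whether $\C^3$ itself has a fixed-point free periodic automorphism.

Both constructions use an idea of Conner and Floyd \cite{cf}, which also underlies the smooth examples on $\R^7$ in \cite{hkms}. If a space without fixed points has a null-homotopic equivariant self-map, then infinitely many copies of it, joined along this map, form a contractible space without fixed points. The difficulty is to do this holomorphically when there is no room for general position. In $\C^3$, we realise the self-map by a Lagrangian cone and repeat it at all scales. For $\C^4$, a null-homotopy is not enough, since the map has to factor through $\C^4$. Here the main tools are the Anders\'en-Lempert theory and an Oka principle of Kusakabe \cite{ku}.

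The cone is built in Section 2 and thickened to a hyperbolic domain in Section 3. Section 4, which is independent of these two, provides the embeddings needed for $\C^4$. The Main Theorem is proved in Section 5.

Throughout, $|\cdot|$ is the Euclidean norm and $v\cdot w=\sum v_jw_j$. An open set in a Stein manifold is called {\it Runge} if it is Stein and the global holomorphic functions are dense among its holomorphic functions.

\section{Lagrangian cones}

In this section and the next, $p_1,p_2,p_3$ and $f$ are as in the Main Theorem. The group $G$ generated by $f$ is the product of the three coordinate rotation groups, and its quotient map is
$$\Pi:\C^3\longrightarrow\C^3,\qquad \Pi(z)=(z_1^{p_1},z_2^{p_2},z_3^{p_3}).$$
The set $\{\zeta\in\C:\zeta^{p_j}\in\R\}$ consists of $2p_j$ rays. Let $E_j$ be the set of these rays and let $\sigma_j:E_j\longrightarrow E_j$ be the rotation through $\pi/p_j$.

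The coordinate planes divide the unit sphere $S^2\subset\R^3$ into cells, and
$$S=\Pi^{-1}(S^2)$$
is the simplicial join $E_1*E_2*E_3$. The simplices over a given cell form one $G$-orbit. For $I\subset\{1,2,3\}$, let $S_I\subset S$ be the join of the $E_j$ with $j\in I$. Since $S$ is homotopy equivalent to a wedge of $2$-spheres, a self-map of $S$ which vanishes on $H_2(S)$ is null-homotopic.

\begin{lemma}\label{chain}
The simplicial chain complex of $S$ has an equivariant endomorphism $\Psi$ which fixes the vertices, preserves the chains of each $S_I$ and vanishes on $H_2(S)$.
\end{lemma}

\begin{proof}
The augmented chain complex of $S$ is the tensor product of the three complexes $\Z[E_j]\longrightarrow\Z$, and $H_2(S)$ is the tensor product of their kernels. Let $n_j\in\Z[E_j]$ be the sum of the $p_j$ rays on which $\zeta^{p_j}\geq0$. Define an equivariant endomorphism $\nu_j$ of the $j$-th complex by
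$$\nu_j(e)=p_je-n_j\quad(e\in E_j),\qquad \nu_j=0\ \text{ on }\Z.$$
On the kernel, it is multiplication by $p_j$. Choose integers $a_1,a_2,a_3$ with
$$1+a_1p_2p_3+a_2p_1p_3+a_3p_1p_2=0$$
and put $\Psi=1+a_1\nu_2\nu_3+a_2\nu_1\nu_3+a_3\nu_1\nu_2$.
\end{proof}

Let $\mathcal F$ be the space of smooth real functions $H$ on $\R^3\setminus\{0\}$, positively homogeneous of degree two, which vanish near the coordinate axes and are independent of $x_j$ near the plane $x_j=0$, for each $j$. For $H\in\mathcal F$, the {\it angles}
$$\theta_j=\frac1{2x_j}\frac{\partial H}{\partial x_j}\qquad(j=1,2,3)$$
are smooth, and $\theta_j=0$ near $x_j=0$. In the variables $t_j=x_j^2$ on an orthant, $H$ is homogeneous of degree one and $\theta=\nabla_tH$. Put
$$c(x)=(x_1\cos\theta_1,\,x_2\cos\theta_2,\,x_3\cos\theta_3).$$

If $c$ has no zero, we define $\Phi:S\longrightarrow S$ by two conditions. For $z\in S$ and $x=\Pi(z)$, we require $\Pi(\Phi(z))=c(x)/|c(x)|$, and we require the $j$-th coordinate of $\Phi(z)$ to lie on the ray nearest to $z_je^{i\theta_j(x)/p_j}$. When the nearest ray is not unique, this coordinate is $0$. Hence $\Phi$ is continuous and equivariant. It fixes the vertices and preserves each $S_I$, so it is cellular.

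\begin{lemma}\label{real}
There is $H\in\mathcal F$ such that $c$ has no zero, $\Phi$ is null-homotopic, and
\begin{equation}\label{signs}
|\theta_j(x)-\theta_j(x')|<\pi\qquad(j=1,2,3)
\end{equation}
whenever $x$ and $x'$ differ only in the signs of their coordinates.
\end{lemma}

\begin{proof}
For $|I|\geq2$ and $\ell=(\ell_j)_{j\in I}$ with integers $0\leq\ell_j<2p_j$, put
$$P_\ell=\big((\ell_j+\tfrac12)\pi\big)_{j\in I}\in\R^I.$$
Choose disjoint closed balls $B_\ell$ in the open simplex $\Delta_I=\{t\in(0,1)^I:\sum t_j=1\}$. Choose $H_0\in\mathcal F$, depending only on $t$, which equals $P_\ell\cdot t$ on the cone over $B_\ell$ for all $I$ and $\ell$. We shall take $H=H_0+h$ with $|\nabla_th|=O(\eta)$, where $\eta>0$ is as small as we please. This gives (\ref{signs}).

We put $h=0$ near the vertices of $S^2$ and define it on the edges, and then on the triangles, so that the cellular chain map $\Phi_\#$ equals $\Psi$. Between these two stages, $h$ is extended from the coordinate planes by the formula
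$$\sum_j\chi(x_j^2/|x|^2)\,h(x^{(j)}).$$
Here $x^{(j)}$ is $x$ with its $j$-th coordinate replaced by $0$, and $\chi$ is a fixed cut-off function, equal to $1$ near $0$, with support so small that the extension vanishes on the balls in the triangles. The extension lies in $\mathcal F$ and retains the bound $O(\eta)$.

Let $\tau$ be an open edge or triangle, identified with $\Delta_I$, and let $\hat\tau=*_{j\in I}\,e_j$ be a simplex over it. Suppose that $c\neq0$ near $\partial\tau$ and that $\Phi_\#=\Psi$ on the faces of $\hat\tau$. By adding $\eta$ times fixed bump functions, we make $h=\eta$ on each $B_\ell$.

On $\tau$, the zeros of $c$ are the points where $\nabla_tH\in(\frac\pi2+\pi\Z)^I$. They form a compact set which misses the balls. As $\nabla_tH$ is homogeneous of degree zero, its image has measure zero in $\R^I$. We can therefore remove these zeros by adding to $h$ a generic, arbitrarily small, linear function of $t$, multiplied by a cut-off function equal to $1$ near them. Now $\Phi$ is defined on $\hat\tau$, and
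$$\Psi(\hat\tau)-\Phi_\#(\hat\tau)$$
is a top-dimensional cycle of $S_I$. The group of such cycles is generated by the spheres
$$o_\ell=\bigotimes_{j\in I}\big(\sigma_j^{\ell_j+1}e_j-\sigma_j^{\ell_j}e_j\big).$$
Since $\sum_\ell o_\ell=0$, every cycle is a combination of the $o_\ell$ with non-negative coefficients, and also one with non-positive coefficients. It is thus enough to show that, by changing $h$ in $B_\ell$, we can add $\varepsilon k\,o_\ell$ to $\Phi_\#(\hat\tau)$ for any $k\geq0$, where the sign $\varepsilon$ is independent of $\ell$.

Lower $h$ to a very small positive constant on a smaller ball, and make $k$ shallow wells there. We can arrange that $|\nabla_th|=O(\eta)$ independently of $k$, that $0$ is a regular value of $h|_{B_\ell}$, and that the critical points of $h|_{B_\ell}$ with negative value are $k$ non-degenerate minima. Then $\nabla_th\neq0$ on $B_\ell$, by Euler's identity, so $c$ still has no zero.

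Identify the union of the rays $\sigma_j^{\ell_j}e_j$ and $\sigma_j^{\ell_j+1}e_j$ with $\R$, the second ray being positive. Before and after the change, $\Phi$ maps $B_\ell$ into the sphere $o_\ell$, and its $j$-th coordinate has the sign of $\partial h/\partial t_j$. So $\Phi_\#(\hat\tau)$ changes by $o_\ell$ times the relative degree of the new and old maps $\nabla_th:B_\ell\longrightarrow\R^I\setminus\{0\}$. The points where $\nabla_th$ is a negative multiple of $(1,\dots,1)$ are exactly the critical points of $h|_{B_\ell}$ with negative value. There were none before the change. There are now $k$, and they all count with the same sign because their Hessians are positive definite. This proves the claim.

By equivariance, $\Phi_\#=\Psi$ on all simplices over $\tau$. At the end of the construction, $\Phi$ vanishes on $H_2(S)$.
\end{proof}

Fix this function $H$. Fix also a smooth $\chi_0:\R^3\longrightarrow[0,1]$, equal to $0$ for $|x|\leq2$ and to $1$ for $|x|\geq3$, and choose $\epsilon\in(0,1)$ so that the Hessian of $\epsilon^2\chi_0(x)|x|^2$ has norm less than $1$. The cone
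$$C=\{\xi=x+iy\in\C^3:|y|<\epsilon|x|\}$$
is strongly pseudoconvex away from its vertex. For $0<\mu<1$ and $0\leq s\leq1$, define
$$\Xi_s(x)=\big(x_j\cos s\theta_j+i\mu^sx_j\sin s\theta_j\big)_{j=1,2,3}\qquad(x\in\R^3\setminus\{0\}).$$
As $\re\Xi_1=c$ has no zero, we can fix $\mu$ so small that $\Xi_1$ takes its values in $C$.

\begin{lemma}\label{lag}
Each $\Xi_s$ is a Lagrangian embedding, and $\mu|x|\leq|\Xi_s(x)|\leq|x|$.
\end{lemma}

\begin{proof}
The map $x+iy\mapsto x+i\mu^sy$ multiplies the symplectic form by a constant, so we need only consider $\xi_j=x_je^{is\theta_j}$. This is an immersion since $\re(e^{-is\theta_j}d\xi_j)=dx_j$. Two points with the same image differ only in signs, and hence coincide by (\ref{signs}). Finally, on each open orthant,
$$\im\sum\overline\xi_j\,d\xi_j=s\sum t_j\,d\theta_j=s\Big(d\sum t_j\theta_j-\sum\theta_j\,dt_j\Big)=0,$$
because $\sum t_j\theta_j=H$ and $\sum\theta_j\,dt_j=dH$.
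\end{proof}

Let $R_0=4/\mu$. Choose a smooth function $s(r)\in[0,1]$, equal to $1$ for $r\leq R_0$ and to $0$ for $r\geq R_1$, where $R_1$ is so large that $\sup|rs'(r)|$ can be taken very small. Put
$$\Xi(x)=\Xi_{s(|x|)}(x),\qquad\Lambda=\Xi(\R^3\setminus\{0\}).$$
On each shell $r\leq|x|\leq r/\mu$, the map $\Xi$ is, after rescaling, $C^1$-close to one of the $\Xi_s$. Two points with the same image must lie in one such shell. Hence $\Xi$ is an embedding and $\Lambda$ is a closed totally real submanifold of $\C^3\setminus\{0\}$. It has the following properties.
\begin{enumerate}
\item[(L1)] In $|\xi|\leq3$, it is a Lagrangian cone contained in $C$. In $|\xi|\geq R_1$, it is $\R^3$.
\item[(L2)] The $j$-th coordinate of $\Xi(x)$ vanishes if and only if $x_j=0$. Near the hyperplane $\xi_j=0$, the manifold $\Lambda$ is invariant under $\xi_j\mapsto-\xi_j$.
\end{enumerate}

\section{Pseudoconvex boundaries}

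We cut off the cone $C$ at the unit sphere and continue it outwards by a thin tube around $\Lambda$. The junction has to be pseudoconvex. Lemma \ref{bend} below is a version of Eliashberg's handle attachment \cite{el} (see also \cite{fk}), for which the conical shape allows a direct proof.

On a thin tubular neighbourhood $N$ of $\Lambda\cap\{1/2\leq|\xi|\leq3R_1\}$, let $a(\xi)$ be the nearest point of $\Lambda$ to $\xi$ and put
$$d=|\xi-a(\xi)|,\qquad u=|\xi|^2-2d^2.$$
The unit ball is given in $N$ by $2d^2<1-u$.

\begin{lemma}\label{bend}
For each small $\delta>0$, there is a smooth convex function $b:\R\longrightarrow(0,\infty)$, equal to $1-u$ for $u\leq1-\delta$ and to a constant $b_0<\delta$ for $u\geq3/2$, such that the boundary of $\{2d^2<b(u)\}$ is smooth and strongly pseudoconvex where $u\geq1-\delta$ and $|\xi|\leq2R_1$.
\end{lemma}

\begin{proof}
Any such function satisfies $-1\leq b'\leq0$, and $2d^2\leq\delta$ at the points in question. Where $b$ is constant there is nothing to prove, since $d^2$ is strictly plurisubharmonic near a totally real manifold. We may therefore assume that $|a|^2\leq2$, so that $\Lambda$ is a Lagrangian cone near $a=a(\xi)$. After a unitary change of coordinates,
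$$T_a\Lambda=\R^3,\qquad a\in\R^3,\qquad\xi=a+id\,n$$
with a unit vector $n\in\R^3$. In particular, $u=|a|^2-d^2$ and
\begin{equation}\label{mono}
2d^2-b(u)\ \text{ increases with $d$ when $a$ is fixed,}
\end{equation}
its derivative with respect to $d^2$ being $2+b'$. So the boundary is smooth.

For $v\in\C^3$, we have
$$\partial(2d^2)(v)=-2id\,(n\cdot v),\qquad\partial u(v)=a\cdot v+id\,(n\cdot v).$$
The Levi form of $2d^2$ is $(1+O(d))|v|^2$, and hence that of $u$ is $O(d)|v|^2$. At a boundary point, the Levi form of $2d^2-b(u)$ is therefore at least
$$(1-A\sqrt b\,)|v|^2-b''\,|\partial u(v)|^2,$$
where $A$ depends only on $\Lambda$. We assume $A\sqrt\delta<1/4$. This expression is positive if $v\neq0$ and $\partial u(v)=0$. For any other complex tangent vector $v$, we may normalise $\partial u(v)=1$. Tangency then gives
$$n\cdot v=\frac{ib'}{2d},\qquad a\cdot v=1+\frac{b'}2\geq\frac12.$$
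Estimating $\re v$ by the second relation and $\im v$ by the first, we obtain $|v|^2\geq\frac18+\frac{b'^2}{2b}$. It suffices to arrange that
\begin{equation}\label{ode}
b''<(1-A\sqrt b\,)\Big(\frac18+\frac{b'^2}{2b}\Big)\qquad(u\geq1-\delta).
\end{equation}

Consider the increasing function
$$P(b)=\tfrac18\,b\,\log(b/b_0)\,e^{-2A\sqrt b}\qquad(b_0\leq b\leq\delta),$$
with $b_0$ so small that $P(\delta/2)>1$. Continue the function $1-u$ beyond $u=1-\delta$ as the solution of $b'=-\sqrt{\min(P(b),1)}$. It reaches $b_0$, with zero slope, after a time $O(\sqrt\delta)$, and we keep it constant from then on. Where it is not affine, it satisfies
$$b''=\tfrac12P'(b)=\tfrac1{16}e^{-2A\sqrt b}+(1-A\sqrt b\,)\frac{b'^2}{2b}.$$
Thus $b$ is convex and $C^1$, and (\ref{ode}) holds with a uniform margin except at two points. Convolution with a narrow even mollifier completes the proof.
\end{proof}

Take $\delta$ small and put
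$$k(x)=\big(1-\chi_0(x/R_1)\big)\frac{b_0}2+\epsilon^2\chi_0(x/R_1)|x|^2.$$
The Hessian of $k$ has norm less than $2$, so $|y|^2-k(x)$ is strictly plurisubharmonic. Define an open set $W\subset\C^3\setminus\{0\}$ by the conditions
$$\begin{array}{ll}
\xi\in C&\text{if }\ |\xi|<1,\\[2pt]
\xi\in N\ \text{ and }\ 2d^2<b(u)\qquad&\text{if }\ 1\leq|\xi|\leq2R_1,\\[2pt]
|y|^2<k(x)&\text{if }\ |\xi|\geq3R_1/2.
\end{array}$$
The last two conditions agree where both apply. Away from $0$, the boundary of $W$ is smooth and strongly pseudoconvex, except along $\partial C\cap\{|\xi|=1\}$, where $W$ is the transversal intersection of $C$ and the unit ball.

Let $R=5R_1$ and $\lambda=4R$. Since $W$ coincides with $C$ both for $|\xi|<1$ and for $|\xi|\geq R$, there is an open set $\Omega\subset\C^3\setminus\{0\}$ such that
$$\lambda\Omega=\Omega,\qquad\Omega=W\ \text{ in }\ \{1/2\leq|\xi|\leq2R\}.$$

\begin{lemma}\label{hyp}
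The set $\Omega$ is complete hyperbolic.
\end{lemma}

\begin{proof}
Let $\Omega'$ be its image in the Hopf manifold $(\C^3\setminus\{0\})/\lambda^{\Z}$. By pushing the boundary slightly outwards and rounding the corner, we obtain a strongly pseudoconvex neighbourhood $U$ of $\overline{\Omega'}$ whose lift meets the sphere $|\xi|=1/2$ only inside $\{|y|<|x|\}$. The latter set never contains both $\xi$ and $i\xi$, so the lift contains no punctured complex line.

A compact analytic set of positive dimension in the Hopf manifold lifts to a $\lambda$-invariant analytic set, which extends across $0$ by the Remmert-Stein theorem. By invariance, the extension is defined by homogeneous polynomials, so it contains a line. Hence $U$ contains no such set, and $U$ is Stein by Grauert's theorem \cite{gr}.

Thus $\Omega'$ is relatively compact in a Stein manifold. Near each boundary point, it is an intersection of at most two strongly pseudoconvex domains, so it is locally complete hyperbolic. By the localisation of the Kobayashi metric, $\Omega'$ is complete hyperbolic, and so is its covering $\Omega$ (see \cite[Chapter 3]{ko}).
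\end{proof}

We call a homotopy in $\C^3$ {\it admissible} if, along each of its tracks, a coordinate which has become zero remains zero. An admissible homotopy lifts through $\Pi$, from any given lift of its initial map. Indeed, one continues the $p_j$-th root along each track for as long as it is non-zero. The result is continuous where that coordinate is non-zero by the covering property, and it is clearly continuous where the coordinate vanishes.

Write $C_r=C\cap\{|\xi|=r\}$. Shrinking $y$ to $0$ and normalising is an admissible deformation of $C_r$ onto the real sphere $rS^2$. We identify $\Pi^{-1}(rS^2)$ with $S$ by scaling.

\begin{lemma}\label{def}
There is an admissible deformation of $\Omega\cap\{|\xi|\leq2R\}$ within itself which is stationary on $\{|\xi|\leq1/2\}$ and carries all other points into $C_{1/2}$. If it is followed by the deformation of $C_{1/2}$ onto $\frac12S^2$, then the lifted map
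$$\Pi^{-1}(2RS^2)\longrightarrow\Pi^{-1}(\tfrac12S^2)$$
is $\Phi$.
\end{lemma}

\begin{proof}
Put $a(\xi)=\re\xi$ for $|\xi|\geq3R_1/2$. First move each point with $|\xi|\geq1$ along the segment to $a(\xi)$, and damp this motion inside the unit ball by a cut-off function supported in $N\cap\{|\xi|>3/4\}$. The segments lie in $W$ by (\ref{mono}). If a point of a segment has $\xi_j=0$, then $a_j=0$ by (L2) and the uniqueness of the nearest point. So this step is admissible. Next slide each point $\Xi(x)$ with $|x|>R_0$ along $\Xi(tx)$ to $\Xi(R_0x/|x|)$. Finally move all points with $|\xi|>1/2$ radially to the sphere $|\xi|=1/2$. These two steps are admissible as well.

A real point $x$ with $|x|=2R$ is carried to a positive multiple of $\Xi_1(x)$. On the way, the argument of its $j$-th coordinate changes by an angle lying between the same consecutive odd multiples of $\pi/2$ as $\theta_j(x)$, or equal to $\theta_j(x)$ if that is such a multiple. The subsequent shrinking of $y$ moves the lifted coordinate onto the nearest ray, and ends over $c(x)/2|c(x)|$. This is the definition of $\Phi$.
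\end{proof}

\section{Runge embeddings}

We now prepare the example on $\C^4$, and start afresh with the notation. Let $m=pq$ with coprime $p,q>1$, and put $\alpha=e^{2\pi i/p}$, $\beta=e^{2\pi i/q}$. A generator of the cyclic group of order $m$ acts on $\C^2\times\C^2$ by
$$(z,\omega)\mapsto(\alpha^{-1}z_1,\,\beta^{-1}z_2,\,\alpha\omega_1,\,\beta\omega_2).$$
It preserves the quadric $Q=\{z\cdot\omega=1\}$ and the polynomially convex sets
$$K_R=\{(z,\omega)\in Q:|z|\leq R,\ |\omega|\leq R\}\qquad(R>1).$$
It also acts, with no fixed point, on the affine manifold
$$Y=\{(w_1,w_2,v_1,v_2,t)\in\C^5:w_1v_1+w_2^qv_2=1\}$$
by $(w,v,t)\mapsto(\alpha w_1,\beta w_2,\alpha^{-1}v_1,v_2,\beta^{-1}t)$.

If the action is ignored, then $Y\cong SL_2(\C)\times\C$, by Danielewski's fibre product argument. Indeed, $Z=\{w_1v_1+w_2^qv_2=1\}\subset\C^4$ and $Q\cong SL_2(\C)$ are principal $\C$-bundles over $\C^2\setminus\{0\}$. As both are Stein, their fibre product is isomorphic to $Z\times\C$ and to $Q\times\C$. Hence $Y$ has Varolin's density property \cite{va}. We use only the consequences (A) and (B) of this property stated below (see \cite{al,fr,va} and \cite[Chapter 4]{fo}). Statement (C) is a special case of Kusakabe's Oka principle for fibrewise complements \cite[Theorem 4.2]{ku}.

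\begin{enumerate}
\item[(A)] Let $E$ be a compact set in $M=Y$ or $M=\C^4$. Let $\Theta_s$ $(0\leq s\leq1)$ be a smooth isotopy of injective holomorphic maps from a neighbourhood of $E$ to $M$, starting at the identity, with each $\Theta_s(E)$ holomorphically convex in $M$. Then $\Theta_1$ is a uniform limit near $E$ of automorphisms of $M$. In particular, a biholomorphism from a ball onto a Runge domain in $\C^4$ is a locally uniform limit of automorphisms of $\C^4$.
\item[(B)] Each point of $Y$ lies in a Runge domain biholomorphic to $\C^4$, namely an attracting basin of an automorphism.
\item[(C)] Let $K\subset\C^2\times\C^2$ be compact and polynomially convex. Let $\phi:\C^2\times\C\longrightarrow\C^2$ be continuous, with $(z,\phi(z,s))\notin K$ for all $(z,s)$, and let $\phi(\cdot,0)$ and $\phi(\cdot,1)$ be holomorphic. Then there is a holomorphic map whose graphs avoid $K$ in the same sense, and which agrees with $\phi$ for $s=0,1$.
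\end{enumerate}

The fibre of $K_R$ over $z$ is non-empty exactly on the shell $1/R\leq|z|\leq R$, where it is a closed disc, or a point, with centre $\overline z/|z|^2$. If the graph of a continuous map $\phi$ avoids $K_R$, we denote by $\operatorname{lk}(\phi)$ the degree of
$$z\mapsto\overline z/|z|^2-\phi(z)\in\C^2\setminus\{0\}$$
on a sphere in the shell. We call $\phi$ {\it equivariant} if its graph is invariant.

\begin{lemma}\label{zero}
For each $R>1$, there is an equivariant polynomial map $\phi:\C^2\longrightarrow\C^2$ whose graph avoids $K_R$ and which satisfies $\operatorname{lk}(\phi)=0$.
\end{lemma}

\begin{proof}
Choose $k,l\geq1$ with $ql\equiv1\pmod p$ and $pk=(p-1)(ql-1)$. Put
$$\phi^1=(az_1^{pk-1},\,0),\qquad\phi^2=(bz_1^{p-1},\,az_2^{ql-1}),\qquad g_i=1-z\cdot\phi^i,$$
where $a$ is large and $b$ is much larger. The graph of $\phi^i$ meets $Q$ over the curve $\Gamma_i=\{g_i=0\}$. We have $|\phi^1|=a^{1/pk}>R$ on $\Gamma_1$ and $|\phi^2|>R$ on the shell, so both graphs avoid $K_R$. On the unit sphere, one reads off
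$$\operatorname{lk}(\phi^1)=1-pk,\qquad\operatorname{lk}(\phi^2)=(p-1)(ql-1).$$

The two curves are disjoint in $|z|\leq R$, since $|z_1|^p=a^{-1/k}$ on the first and $|z_1|^p\leq(1+aR^{ql})/b$ on the second. Hence $e_1g_1+e_2g_2=1$ for some functions $e_1,e_2$ holomorphic near this closed ball. As $e_1+e_2-1$ vanishes at $0$, it equals $z\cdot\psi$ for a holomorphic map $\psi$. By averaging, we can take $e_1,e_2$ invariant and $\psi$ equivariant. The equivariant map
$$\phi=e_2g_2\,\phi^1+e_1g_1\,\phi^2+g_1g_2\,\psi$$
satisfies $1-z\cdot\phi=g_1g_2$ and $\phi=\phi^i$ on $\Gamma_i$. So its graph avoids $K_R$.

To compute $\operatorname{lk}(\phi)$, multiply $\overline z/|z|^2-\phi$ by the matrix with rows $(z_1,z_2)$ and $(-\overline z_2,\overline z_1)$. The result is
$$(1-z\cdot\phi,\ \ \overline z_2\phi_1-\overline z_1\phi_2).$$
This operation changes the degree by a constant, and the case $\phi=0$ shows that the new degree is $\operatorname{lk}(\phi)-1$. On a generic sphere, the new degree is, up to a universal sign, the winding number of the second component along the oriented link $\{1-z\cdot\phi=0\}$. It is therefore the sum of the contributions of $\Gamma_1$ and $\Gamma_2$:
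$$\operatorname{lk}(\phi)-1=(\operatorname{lk}(\phi^1)-1)+(\operatorname{lk}(\phi^2)-1)=-1.$$
A Taylor polynomial of $\phi$ of high degree has the required properties.
\end{proof}

\begin{lemma}\label{path}
For each $R>1$, there is a polynomial map $\phi(z,s)$ such that $w=\omega-\phi(z,s)$ has the following properties:
\begin{enumerate}
\item[\rm(i)] $w\neq0$ on $K_R\times[0,1]$;
\item[\rm(ii)] $\phi(\cdot,0)$ is equivariant, and $\re w_1>0$ on $K_R\times\{1\}$;
\item[\rm(iii)] as a polynomial in $z_1$, the function $z\cdot\phi(z,s)$ has positive degree $N$ and a constant leading coefficient.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the map of Lemma \ref{zero}. Over the shell, push its values radially away from $\overline z/|z|^2$ until they lie in $|\omega|>R$. The graph avoids $K_R$ throughout, since the fibres are convex. The resulting map from the shell to $\{|\omega|>R\}$ has degree zero, so it is homotopic to the constant $(-2R,0)$. There is no constraint outside the shell, so Tietze's theorem provides a continuous map as in (C) joining the original map to this constant. By (C), it can be taken holomorphic.

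Approximate it by a polynomial, and restore the values at $s=0,1$ by a small correction affine in $s$. Finally add $\epsilon z_1^{N-1}$ to the first component, where $N$ is a large multiple of $p$ and $\epsilon\neq0$ is small.
\end{proof}

\begin{lemma}\label{small}
For each $R>1$, there is an equivariant injective holomorphic map $j$ from a neighbourhood of $K_R$ in $\C^4$ to $Y$ such that $j(K_R)$ is holomorphically convex and lies in a Runge domain biholomorphic to $\C^4$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{path} to $K'=K_{R+2}$. Near the polynomially convex set $K'\times[0,1]$, there are holomorphic functions $\tau_1,\tau_2$ with $w_1\tau_1+w_2^q\tau_2=1$. For $s=0$, averaging gives a solution which transforms like $(v_1,v_2)$. Convex combinations of solutions are solutions. After prefixing a segment to the path and reparametrising, we may thus assume that $\tau$ is smooth in $s$ and equivariant at $s=0$. For $\lambda>0$, define
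$$j_s(z,\omega)=(w_1,\ w_2,\ \tau_1-\lambda z_1w_2^q,\ \tau_2+\lambda z_1w_1,\ z_2)\in Y.$$
The map $j_0$ is equivariant. If the third and fourth coordinates are divided by $\lambda$, then $j_s$ tends, as $\lambda\to\infty$, to
$$P_s=(w_1,\ w_2,\ -z_1w_2^q,\ z_1w_1,\ z_2),$$
which is an injective immersion on $\{w\neq0\}$. So for large $\lambda$, all the $j_s$ are injective on a fixed neighbourhood of $K'$ in $\C^4$.

We show that each $j_s(K_R)$ is polynomially convex when $\lambda$ is large. Let $\mathcal B$ be the subalgebra of $\C[Q]$ generated by the components of $P_s$. Then $\C[Q]=\mathcal B[z_1]$, and on $Q$ we have
$$z\cdot\phi(z,s)=1-z_1w_1-z_2w_2\in\mathcal B.$$
By Lemma \ref{path}(iii), the powers $z_1^k$ with $k<N$ generate $\C[Q]$ as a $\mathcal B$-module. Hence $\mathcal B$ contains the ideal $(w_1^N,w_2^{qN})$ of $\C[Q]$. This ideal has no zero on $K'$, so by the Oka-Weil theorem its uniform closure on $K'$ contains $1$, and with it all polynomials. Using the compactness of $[0,1]$, we can therefore fix $\lambda$ so that, for each $s$, there is a polynomial map $\rho:\C^5\longrightarrow\C^4$ with $\rho\circ j_s$ as close as we wish to the identity on $K'$.

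Let $r(z,\omega)=(z/(z\cdot\omega),\omega)$, which retracts $\{|z\cdot\omega-1|<1\}$ onto $Q$, and let $U$ be the interior of $K_{R+1}$ in $Q$. The map $\kappa=r\circ\rho\circ j_s$ is close to the identity on $K'$. So it has an inverse on $U$, and $\kappa(K_R)$ is holomorphically convex in $U$. Now $j_s\circ\kappa^{-1}$ is a section of $r\circ\rho$ over $U$. It is therefore a closed embedding of $U$ in the Runge open set $(r\circ\rho)^{-1}(U)\subset\C^5$. It follows that $j_s(K_R)$ is polynomially convex.

By (A), an automorphism of $Y$ carries $j_0(K_R)$ into $Y^+=\{\re w_1>0\}$. This is a Runge domain in $Y$, and the coordinates $(w_1,w_2,v_2,t)$ identify it with a half-space in $\C^4$. Choose a point of $Y^+$ and a Runge domain $F\cong\C^4$ around it, by (B). The homotheties of $Y^+$ towards this point have Runge images. By (A) again, an automorphism $\Theta$ of $Y$ carries $j_0(K_R)$ into $F$. Then $j=j_0$ and the domain $\Theta^{-1}(F)$ are as required.
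\end{proof}

Let $Y_r=\{y\in Y:|y|<r\}$, which is an invariant Runge open set.

\begin{proposition}\label{emb}
For each $r$, there is an equivariant injective holomorphic map $e:Y_r\longrightarrow Y$ whose image is Runge, and is relatively compact in a Runge domain biholomorphic to $\C^4$.
\end{proposition}

\begin{proof}
Take $0<\epsilon<r^{-2}$ and write $\gamma=1-\epsilon w_2t$. The formulae
$$\omega=w,\qquad z=(\gamma v_1,\ \gamma w_2^{q-1}v_2+\epsilon t),\qquad\zeta=\gamma v_2$$
define a biholomorphism between the Runge open sets
$$\{|\epsilon w_2t|<1\}\subset Y\qquad\text{and}\qquad\{|\omega_2z_2-\omega_2^q\zeta|<1\}\subset Q\times\C.$$
Its inverse is given by $t=(z_2-\omega_2^{q-1}\zeta)/\epsilon$ and $v=(z_1,\zeta)/\gamma$. It is equivariant, for the trivial action on $\zeta$, and maps $Y_r$ into a bounded part of some $K_R\times\C$. Next,
$$(z,\omega,\zeta)\mapsto((1+\delta\zeta)z,\,\omega)$$
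maps $\{|\delta\zeta|<1\}$ equivariantly and biholomorphically onto the Runge open set $\{|z\cdot\omega-1|<1\}\subset\C^4$. By taking $\delta\neq0$ small, we embed $Y_r$ as a Runge open set in any prescribed neighbourhood of $K_R$.

Let $j$ be given by Lemma \ref{small}. The set $j(K_R)$ has a Runge neighbourhood $O$ which lies in the image of $j$ and is relatively compact in a Runge copy of $\C^4$. Embed $Y_r$ in $j^{-1}(O)$ as above, and compose with $j$. The image is Runge in $O$, and hence in $Y$.
\end{proof}

\section{The Denjoy-Wolff alternative}

We can now prove the two parts of the Main Theorem.

\begin{theorem}\label{three}
Let $p_1,p_2,p_3>1$ be pairwise coprime. There is a bounded, contractible, complete hyperbolic domain $D\subset\C^3\setminus\{0\}$ which is invariant under the map $f(z)=(e^{2\pi i/p_j}z_j)_j$. The Denjoy-Wolff alternative holds on all contractible taut manifolds of dimension $n$ if and only if $n\leq2$.
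\end{theorem}

\begin{proof}
In the notation of Section 3, let
$$D=\Pi^{-1}\big(\Omega\cap\{|\xi|<1\}\big).$$
This is a bounded invariant open set which omits $0$.

Let $E\subset D$ be compact, and choose $k\geq0$ such that $|\xi|\geq r=\lambda^{-k}/2$ on $\Pi(E)$. Move $\Pi(E)$ radially into $|\xi|\leq1/2$, and apply the deformation of Lemma \ref{def} at the scales $\lambda^{-1},\dots,\lambda^{-k}$ in turn. This carries $\Pi(E)$ into $C_r$, and from there into $rS^2$. All these homotopies are admissible, so $E$ can be deformed in $D$ into $\Pi^{-1}(rS^2)\cong S$. By one more application of Lemma \ref{def}, the inclusion of this copy of $S$ in $D$ factors, up to homotopy, through $\Phi$. It is null-homotopic by Lemma \ref{real}. Thus every compact subset of $D$ contracts to a point in $D$. Hence $D$ is connected and, by Whitehead's theorem, contractible.

By Lemma \ref{hyp}, the set $\Omega\cap\{|\xi|<1\}$ is complete hyperbolic, being an intersection of two such sets. The map $\Pi$ is proper and does not increase Kobayashi distances, so the closed Kobayashi balls of $D$ are compact. Therefore $D$ is complete hyperbolic, and in particular taut and pseudoconvex.

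The only fixed point of $f$ in $\C^3$ is $0$, and all its orbits are finite. So the alternative fails on $D$, and on $D\times\mathbb{D}^{n-3}$ for $n>3$. It holds for $n\leq2$ by Abate's result, Proposition \ref{low}(i).
\end{proof}

\begin{theorem}\label{four}
Let $n\geq4$ and $m\geq2$. Then $\C^n$ admits a fixed-point free holomorphic automorphism of order $m$ if and only if $m$ is not a prime power.
\end{theorem}

\begin{proof}
The condition is necessary by Smith theory. For the converse, we may assume $n=4$, by taking products with the identity. Write $m=pq$ as in Section 4, and let $B(R)$ be the open ball of radius $R$ about $0$ in $\C^4$.

Using Proposition \ref{emb}, we choose inductively numbers $r_k,R_k>k+2$, equivariant embeddings $e_k:Y_{r_k}\longrightarrow Y$ and injective holomorphic maps $\chi_k:\C^4\longrightarrow Y$, all with Runge images, such that
$$e_k(Y_{r_k})\subset\chi_k(B(R_k-1)),\qquad\chi_k(B(R_k+1))\subset Y_{r_{k+1}}\qquad(k\geq1).$$
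The map $\chi_{k+1}^{-1}\circ e_{k+1}\circ\chi_k$ sends $B(R_k+1)$ onto a Runge domain in $\C^4$. By (A), we can compose $\chi_{k+1}$ with an automorphism of $\C^4$, before $R_{k+1}$ is chosen, so that
\begin{equation}\label{close}
|\chi_{k+1}^{-1}\circ e_{k+1}\circ\chi_k-\mathrm{id}|<2^{-k-2}\quad\text{on }B(R_k).
\end{equation}

Let $X$ be the increasing union of the manifolds $Y_{r_k}$ along the maps $e_k$. As these maps are equivariant, $X$ has an automorphism of order $m$ without fixed points. It remains to identify $X$.

The sets $X_k=\chi_k(B(R_k))$ increase, and the smaller sets $\chi_k(B(R_k-1))$ already exhaust $X$. By (\ref{close}), the charts $\chi_k^{-1}:X_k\longrightarrow\C^4$ converge locally uniformly to a holomorphic map $\psi:X\longrightarrow\C^4$, and
$$|\psi\circ\chi_k-\mathrm{id}|\leq1/4\quad\text{on }B(R_k).$$
By the Cauchy estimates, $\psi\circ\chi_k-\mathrm{id}$ is a strict contraction on $B(R_k-1)$. Hence $\psi\circ\chi_k$ is injective on this ball, and its image contains $B(R_k-2)$. It follows that $\psi$ is a biholomorphism of $X$ onto $\C^4$.
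\end{proof}

Together with Proposition \ref{low}(ii), the two theorems determine the first dimension in which each order occurs.

\begin{corollary}
Let $m\geq2$ not be a prime power. The least dimension of a contractible complex manifold with a fixed-point free automorphism of order $m$ is four if $m$ has exactly two prime factors, and three otherwise.
\end{corollary}

\begin{xrem}
Let a finite group $G$ contain a cyclic subgroup $G_0$ whose order is not a prime power, and let $G_0$ act on $\C^4$ as in Theorem \ref{four}. The $G_0$-equivariant maps $G\longrightarrow\C^4$ form a manifold biholomorphic to $\C^{4[G:G_0]}$, on which $G$ acts by translation. A fixed point would be a constant map with value f'ixed by $G_0$. Hence $G$ also acts holomorphically on an affine space without a fixed point.
\end{xrem}

\section{Appendix}

The following results show that the dimensions above cannot be lowered. Part (i) is due to Abate \cite{ab}, and part (ii) is a complex version of Smith's obstruction \cite{sm}.

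\begin{proposition}\label{low}
Let $M$ be a contractible complex manifold.
\begin{enumerate}
\item[\rm(i)] If $M$ is taut and $\dim M\leq2$, then $M$ satisfies the Denjoy-Wolff alternative.
\item[\rm(ii)] An automorphism $f$ of $M$ of finite order $m$ has a fixed point if $\dim M\leq2$, or if $\dim M=3$ and $m$ has at most two prime factors.
\end{enumerate}
\end{proposition}

\begin{proof}
By Smith theory \cite[Chapter III]{br}, a non-trivial $p$-group of automorphisms of a contractible complex manifold has as its fixed set a non-empty, connected, proper submanifold which is acyclic modulo $p$. If this set has dimension at most one, it is a point, a disc or a plane, and every compact group of automorphisms of it has a fixed point. Applying this to a subgroup of prime order, we see that a compact abelian Lie group of automorphisms has a fixed point when $\dim M\leq2$.

(i) Suppose that the iterates of $f$ are not compactly divergent. By \cite{ab}, the map $f$ restricts to an automorphism of a holomorphic retract $M'$ of $M$, and generates a relatively compact subgroup of the Lie group $\operatorname{Aut}(M')$. As $M'$ is contractible, the preceding remark gives a fixed point.

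(ii) It remains to consider $\dim M=3$ and $m=p^aq^b$, with distinct primes $p,q$ and $a,b\geq1$. Let $F_p$ and $F_q$ be the fixed sets of the two Sylow subgroups. If $f$ has no fixed point, they are disjoint, and by the first paragraph they are both hypersurfaces.

The line bundle of the divisor $F_q$ is topologically trivial. So there is a continuous function $h$ on $M$ which is locally a holomorphic defining function of $F_q$ times a non-vanishing factor. Let $g$ generate the Sylow $q$-subgroup. Since $M$ is simply connected, $h\circ g=e^kh$ for a continuous function $k$, and
$$\sum_{j=0}^{q^b-1}k\circ g^j=2\pi il$$
for some integer $l$. On $F_q$, the value of $e^k$ is the eigenvalue of $g$ in the normal direction, which is not $1$. Hence $q^b$ does not divide $l$.

On the other hand, $H_1(F_p;\Z)$ is $p$-divisible, so $H^1(F_p;\Z)=0$ and $h=e^L$ on $F_p$ for a continuous function $L$. On this connected set, $k=L\circ g-L+2\pi ir$ with $r\in\Z$. Summing over the powers of $g$ gives $l=q^br$, a contradiction.
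\end{proof}

\end{document}
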